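\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Ot}{\widetilde O}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\tr}{{\rm tr}\,}
\newtheorem{theor}{Theorem}
\renewcommand{\thetheor}{\Alph{theor}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newenvironment{pf}{\noindent{\em Proof.} }{\hfill$\Box$\medskip}
\begin{document}

\begin{center}
{\Large The slope of ${\cal A}_g$ to second order.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip.2in

\noindent
Abstract: {\em We show that Tai's dimension count for Siegel cusp forms of
small slope is sharp up to a factor which grows more slowly than any power of the
degree $g$. This determines the first two terms in the asymptotic expansion of
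the slope of the moduli space of principally polarized abelian varieties.}

\section{Introduction.}
Let $F(\tau)=\sum_T a(T)e^{2\pi i\,\tr(T\tau)}$ be a non-zero cusp form of weight
$k$ for $\Sp_{2g}(\Z)$ and let $b=\min\{T_{gg}:a(T)\ne0\}$ be its order of
vanishing at the boundary. On the partial compactification of ${\cal A}_g$ it
defines an effective divisor of class $k\lambda-bD$, where $\lambda$ is the
determinant of the Hodge bundle and $D$ is the boundary divisor. The infimum
$s_g$ of the ratios $k/b$ is the slope of the effective cone, and its
determination is a long-standing problem, see \cite{G} and \cite{CFM}. By comparing
the dimension of the space of forms with the number of vanishing conditions, Tai
\cite{T} obtained the bound
\begin{equation}\label{tai}
(4\pi^2/s_g)^g\ \ge\ 2\zeta(2g)\,g!,
\end{equation}
see also \cite{G}. In the opposite direction there are bounds in terms of Hermite
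constants, see Poor and Yuen \cite{PY}, and Bakker and Grushevsky \cite{BG} have
recently shown that $s_g$ has order $1/g$. This determines the left hand side of
(\ref{tai}) up to a factor $e^{O(g)}$. We reduce that factor to $g^{o(1)}$.

\begin{theor}\label{thA}
There is an absolute constant $C_0$ such that, for all large $g$, every non-zero
cusp form for $\Sp_{2g}(\Z)$ of weight $k$ and vanishing order $b$ satisfies
\[ (4\pi^2b/k)^g\ <\ g!\,\exp\big(C_0(\log g)^{2/3}\log\log g\big). \]
\end{theor}

\noindent
In combination with (\ref{tai}) this gives

\begin{theor}\label{thB}
As $g\to\infty$,
\[ \frac{4\pi^2e}{s_g}=g+\frac12\log g+O\big((\log g)^{2/3}\log\log g\big). \]
\end{theor}

\noindent
We do not decide whether the error term is in fact bounded.

The problem is related to sphere packing. At a point where the Petersson norm of
$F$ is maximal, every non-zero period has squared length at least $4\pi b/k$. In
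this way (\ref{tai}) corresponds to the Minkowski--Hlawka bound, in the symplectic
form of Buser and Sarnak \cite{BS}. For general lattices, Klartag \cite{K} has
improved the Minkowski--Hlawka bound by the square of the dimension.
Theorem \ref{thA} says that Tai's bound cannot be improved by any power of the
dimension. The known upper bounds for packings are exponentially far from what
would be needed here, and we do not use them.

Instead, we average the norm of $F$ over the abelian varieties which carry a system
of periods with a prescribed Gram matrix. We construct holomorphic discs which run
into the cusps of all these periods, see Proposition \ref{disc}. For certain Gram
matrices, which we call stars, the vanishing of $F$ forces the average at the
centre of the disc to be smaller than the average on its boundary. Propositions
\ref{upper} and \ref{star} show that this is impossible.

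The formula for the discs is the usual one from boundary Nevanlinna--Pick
interpolation, see \cite{BGR}. Attaching further discs along the boundary of a
given one is an idea from Poletsky's theory \cite{P}. The variance estimates follow
the method of Rogers \cite{R}, which was carried out for single vectors in
symplectic lattices by Kelmer and Yu \cite{KY}.

\section{Modular forms and symplectic lattices.}
Throughout, $g$ is large and $L=\log g$. We put $M=\exp(C_0L^{2/3}\log L)$, where
$C_0$ will be chosen in Section \ref{Stars}, and we define $r$ by
\[ \pi^gr^g=M\,g!, \qquad\mbox{so that}\qquad r\sim g/\pi e. \]
We argue by contradiction, and fix a non-zero cusp form $F$ with $4\pi b/k\ge r$.

The letters $c,C$ denote positive absolute constants. The symbol $\Ot(x)$ denotes a
number or a matrix of norm at most $xL^{O(1)}$. When it occurs both in the
hypotheses and in the conclusion of a statement, the exponent in the conclusion
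depends only on the exponents in the hypotheses. We write $A^{\sf T}$ for the
transpose and $A^*$ for the conjugate transpose of a matrix $A$.

\subsection{Period matrices.}
Let $J=\left(\begin{smallmatrix}0&-I\\ I&0\end{smallmatrix}\right)$,
$G=\Sp_{2g}(\R)$ and $\Gamma=\Sp_{2g}(\Z)$. A period matrix is a complex
$g\times2g$ matrix $\Pi=(\Pi_1,\Pi_2)$ with
\[ \Pi J\Pi^{\sf T}=0,\qquad R(\Pi):=\tfrac i2\,\Pi J\Pi^*>0. \]
Then $\tau=\Pi_2^{-1}\Pi_1$ lies in the Siegel space, and $R(\tau,I)=\im\tau$. The
function $F(\Pi):=\det(\Pi_2)^{-k}F(\tau)$ is holomorphic and invariant under right
multiplication by $\Gamma$. The logarithm of the Petersson norm,
\[ u(\Pi):=\frac1k\log|F(\Pi)|^2+\log\det R(\Pi), \]
is a function on ${\cal A}_g$. It is bounded above because $F$ is a cusp form.

For a primitive vector $x\in\Z^{2g}$ let $U_x(\theta)=I+\theta xx^{\sf T}J$. When $x$
is the last basis vector, right multiplication by $U_x(\theta)$ adds $\theta$ to
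$\tau_{gg}$. Since $\Gamma$ is transitive on primitive vectors, the Fourier
expansion of $F$ gives
\begin{equation}\label{decay}
\frac1k\log|F(\Pi U_x(\theta))|^2\le-r\,\im\theta+{\rm const}\qquad(\im\theta\ge0),
\end{equation}
uniformly for $\Pi$ in a compact set.

We regard an $n$-tuple $X=(x_1,\dots,x_n)$ of vectors of $\Z^{2g}$ as a matrix, and
call it primitive if it is a basis of a direct summand. We always have $n\le3L$.
Put
\[ H(\Pi,X):=(\Pi X)^*R(\Pi)^{-1}\Pi X. \]
The imaginary part of this matrix is $X^{\sf T}JX$. Its diagonal entries are called
the norms of the $x_j$. By a {\em Gram matrix} we mean a positive definite
Hermitian matrix $H$ with integral imaginary part. We call it {\em regular} if
\[ H_{jj}=r+\Ot(1),\qquad H_{jl}=\Ot(\sqrt g)\quad(j\ne l). \]

\subsection{The mean value formula.}
We denote by $\E$ the mean over $\Pi=(iI,I)\gamma$, where $\gamma\in G/\Gamma$ is
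distributed according to the invariant probability measure. Under
$\Xi\mapsto\Xi^*\Xi$, Lebesgue measure on the complex $g\times n$ matrices goes to
the measure on positive definite matrices with the Wishart density
\[ \delta(H)=\det(H)^{g-n}\prod_{j=0}^{n-1}\frac{\pi^{g-j}}{(g-j-1)!}. \]
We put $\delta=0$ on all other Hermitian matrices.

\begin{lem}\label{mean}
There are numbers $\alpha(m)=1+O(2^{-g})$ such that for measurable $f\ge0$
\[ \E\sum_{X\ {\rm primitive}}f(H(\Pi,X))=\int f\,d\nu
:=\sum_m\alpha(m)\int f(S+im)\,\delta(S+im)\,dS. \]
Here $m$ runs over the integral alternating and $S$ over the real symmetric
$n\times n$ matrices.
\end{lem}

\begin{pf}
This is a case of the Siegel--Weil mean value theorem, see \cite{W}. By Witt's
theorem, the independent $n$-tuples with $X^{\sf T}JX=m$ form one orbit of the
symplectic group over any field. The stabilizer is an extension of a symplectic
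group by a unipotent group. Both groups have Tamagawa number $1$, so the mean of
the sum over these tuples is the adelic integral for the gauge form $dX/dm$. The
real factor is the integral in the statement. At a prime $p$ we choose the vectors
modulo $p$ one after the other. The $(j+1)$-st vector lies in an affine space with
$p^{2g-j}$ elements, and at most $p^j$ of these are excluded by primitivity. The
local factor is therefore $\prod_{j<n}(1-\epsilon_j)$ with
$0\le\epsilon_j\le p^{2j-2g}$.
\end{pf}

Let $X$ be a primitive $n$-tuple and let $v\in\Z^{2g}$ lie outside its span. Then
$v=dv_0+Xq$ in a unique way, with $d\ge1$, $q\in\{0,\dots,d-1\}^n$ and $(X,v_0)$
primitive. We call $d$ the index of $(X,v)$. For fixed $d$ and $q$, passing from
$(X,v_0)$ to $(X,v)$ is injective on the matrices $m$, multiplies $\det H$ by $d^2$
and multiplies $dS$ by $d^{n+2}$. Hence
\begin{equation}\label{index}
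\E\sum_{(X,v)\ {\rm of\ index}\ d}f(H(\Pi,(X,v)))\le2\,d^{\,2n-2g}\int f\,d\nu .
\end{equation}

On regular matrices we use the coordinates
\begin{equation}\label{coord}
H_{jj}=r\Big(1+\frac{\sigma_j}g\Big),\qquad
H_{jl}=\frac r{\sqrt g}(\xi_{jl}+i\eta_{jl})\quad(j<l).
\end{equation}
Expanding $\log\det(H/r)$ to second order, we find
\begin{equation}\label{gauss}
d\nu=\big(1+\Ot(g^{-1/2})\big)\prod_jMe^{\sigma_j}d\sigma_j
\prod_{j<l}\frac1\pi e^{-\xi_{jl}^2-\eta_{jl}^2}\,d\xi_{jl}\,d\eta_{jl},
\end{equation}
where $d\eta_{jl}$ gives mass $\sqrt g/r$ to each point of $(\sqrt g/r)\Z$. We also
need two rough bounds, valid whenever all $H_{jj}\le r+\Ot(1)$:
\begin{equation}\label{rough}
\delta(H)\le e^{\Ot(1)},\qquad\mbox{and}\qquad
\delta(H)\le e^{-cg}\ \mbox{ if }\ \|H-rI\|>r/10 .
\end{equation}
They follow by applying $\log x\le x-1$ to the eigenvalues of $H/r$; this inequality
has a fixed margin when $|x-1|>1/10$. The set of all such positive definite $H$ has
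measure at most $e^{\Ot(1)}$, whether the imaginary coordinates are summed or
integrated.

\begin{lem}\label{amalg}
Let $H_1,H_2$ be Gram matrices with a common principal submatrix $H_0$, possibly
empty. Let $H$ be the Hermitian matrix obtained by gluing them along $H_0$, and let
$B$ be its undetermined block. Assume that $H_1,H_2$ are regular, or else that each
has one more row than $H_0$ and that $h_j:=\det H_j/\det H_0\ge r$ for $j=1,2$. Then
\[ \sum_{\im B\ {\rm integral}}\int\delta(H)\,d\,\re B
=\big(1+O(g^{-40})\big)\frac{\delta(H_1)\delta(H_2)}{\delta(H_0)}. \]
\end{lem}

\begin{pf}
If the sum is replaced by an integral, the formula is exact, by Fubini's theorem for
the columns of $\Xi$ and unitary invariance. Consider
$\phi(x)=(1-(x-x_0)^2/\varrho^2)_+^N$ with $g/2\le N\le g$ and $\varrho\ge r/2$. Its
$100$-th derivative has $L^1$ norm $O((\sqrt g/\varrho)^{100})\int\phi$. Poisson
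summation therefore gives $\sum_{x\in\Z}\phi(x)=(1+O(g^{-50}))\int\phi$.

In the second case $\det H=(h_1h_2-|B-B_0|^2)\det H_0$ for some $B_0$. The integral
over $\re B$ is a multiple of such a function $\phi$, and we are done.

In the first case we replace the integrals over the entries of $\im B$ by sums, one
at a time. As a function of one such entry, $\det H$ is quadratic. If the
corresponding line meets the set $\|H-rI\|\le r/10$, then $\delta$ restricts on it
to a multiple of a function $\phi$. By (\ref{rough}) all other lines together
contribute at most $e^{-cg+\Ot(1)}$, whereas the right hand side is at least
$e^{-\Ot(1)}$.
\end{pf}

\subsection{Averages of the Petersson norm.}
For $t>0$ put $W_t=\E\,e^{tu}>0$.

\begin{lem}\label{gap}
There is an absolute constant $t_0>0$ such that $W_{2t}\le2W_t^2$ for $t\le t_0$.
\end{lem}

\begin{pf}
Embed $\Sp_4(\R)$ in $G$ in the standard way. Fix on it a continuous, symmetric,
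compactly supported, ${\rm U}(2)$-bi-invariant probability density which is positive
at the identity. Let ${\cal K}$ be the resulting averaging operator on $G/\Gamma$. By
Moore's theorem \cite{M}, $\Sp_4(\R)$ acts ergodically on $G/\Gamma$. It has property
(T), so ${\cal K}$ has norm at most $1-c$ on the $L^2$ functions of mean zero, with $c$
independent of $g$, see Ch.\,6 of \cite{BHV}.

In the bounded model of the Siegel space of degree $2$, centred at any given point,
the restriction of $u$ is the sum of a plurisubharmonic function and
$\log\det(I-Z\bar Z)$. Hence $u\le{\cal K}u+C$, and $e^{tu}\le e^{Ct}{\cal K}e^{tu}$ by
Jensen's inequality. Taking $L^2$ norms we get
\[ W_{2t}\le e^{2Ct}\big(W_t^2+(1-c)^2(W_{2t}-W_t^2)\big), \]
which implies the lemma.
\end{pf}

Let $H$ be a Gram matrix and let $X$ be a primitive tuple with $X^{\sf T}JX=\im H$.
Denote by $G_X$ and $\Gamma_X$ the subgroups which fix each vector of $X$. The period
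matrices with $H(\Pi,X)=H$ form one orbit of ${\rm GL}_g(\C)\times G_X$. So the mean of
$e^{tu(\Pi\kappa)}$ over $\kappa\in G_X/\Gamma_X$ is the same for all of them. We
average this mean over the $\Gamma$-orbits of such tuples $X$, with weights
proportional to the volumes of $G_X/\Gamma_X$, and denote the result by $\Psi_t(H)$.
By unfolding,
\begin{equation}\label{unfold}
\E\Big[e^{tu}\sum_{X\ {\rm primitive}}f(H(\Pi,X))\Big]=\int f\,\Psi_t\,d\nu .
\end{equation}
Note that $\Psi_t(S^{\sf T}HS)=\Psi_t(H)$ for $S\in{\rm GL}_n(\Z)$.

\section{Holomorphic discs.}

\subsection{Lengthening the periods.}
The first inequality makes no use of the vanishing of $F$.

\begin{lem}\label{mono}
Let $H$ be a Gram matrix and $\Delta$ a real positive semi-definite matrix. Then
\[ \Psi_t(H)\le\Big(\frac{\det(H+\Delta)}{\det H}\Big)^{2t}\,\Psi_t(H+\Delta). \]
\end{lem}

\begin{pf}
We may assume that $\Delta=qq^{\sf T}$ with $0\ne q\in\R^n$. Take $\Pi$ and $X$ with
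$R(\Pi)=I$ and $H(\Pi,X)=H$, and put $\Xi=\Pi X$. Let $v=\Xi H^{-1}q$, and let $e$ be a
unit vector of $\C^g$ orthogonal to the columns of $\Xi$. For $s:=|\zeta|^2|v|^2<1$,
the matrix
\[ \Pi_\zeta=\Pi+\zeta\,(ve^{\sf T}+ev^{\sf T})\,\overline\Pi \]
is a period matrix, with $R(\Pi_\zeta)=I-|\zeta|^2(vv^*+|v|^2ee^*)$ and
$\Pi_\zeta X=\Xi+\zeta eq^{\sf T}$. It follows that
\[ H(\Pi_\zeta,X)=H+\frac{2|\zeta|^2}{1-s}\,qq^{\sf T},\qquad
\det R(\Pi_\zeta)=(1-s)^2,\qquad\frac{\det H(\Pi_\zeta,X)}{\det H}=\frac{1+s}{1-s}. \]
Choose $|\zeta|$ so that $H(\Pi_\zeta,X)=H+\Delta$. As $\log|F(\Pi_\zeta)|$ is
subharmonic, $u(\Pi)$ is at most the mean of $u(\Pi_\zeta)-2\log(1-s)$ over this
circle. The same holds after right multiplication by $\kappa\in G_X$. We
exponentiate, apply Jensen's inequality and average.
\end{pf}

\subsection{Discs through several cusps.}\label{Discs}
Let $m$ be an integral alternating $n\times n$ matrix. Let $z_1,\dots,z_n$ be distinct
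real numbers and $Z={\rm diag}(z_j)$. Let $P$ be a real symmetric positive definite
matrix with
\begin{equation}\label{pick}
P_{jl}=\frac{m_{jl}}{z_l-z_j}\qquad(j\ne l).
\end{equation}
For $z=x+iy$ with $y\ge0$, different from the $z_j$, we define
\[ A=P^{-1}(Z-z)^{-1},\qquad T=I+Am,\qquad Q=APA^*,\qquad
\theta_j(z)=\frac1{P_{jj}(z_j-z)}. \]
For a Gram matrix $H$ with imaginary part $m$ we put
\[ H(z)=T^*(H^{-1}+yQ)^{-1}T. \]
Finally, let $d\omega_y=y\,dx/\pi(x^2+y^2)$ be the harmonic measure of the point $iy$.

\begin{prop}\label{disc}
Each $H(z)$ is a Gram matrix with imaginary part $m$. For $y>0$ we have
\[ \Psi_t(H(iy))\le e^{t\chi}\int_\R\Psi_t(H(x))\,d\omega_y(x), \]
where $\chi=\log\det(I+yQ(iy)H)-r\sum_j\im\theta_j(iy)$.
\end{prop}

\begin{pf}
Take a primitive $X$ and a period matrix $\Pi$ with $H(\Pi,X)=H$. Put $\Xi=\Pi X$ and
\[ \gamma(z)=I+XAX^{\sf T}J. \]
Condition (\ref{pick}) says that $B:=A^{-1}=(Z-z)P$ satisfies $B+m=B^{\sf T}$. In
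particular $T=AB^{\sf T}$ has determinant $1$. Multiplying out, we get
\begin{align*}
\gamma J\gamma^{\sf T}&=J+XA(B+m-B^{\sf T})A^{\sf T}X^{\sf T}=J,\\
\gamma J\gamma^*&=J+XA(B+m-B^*)A^*X^{\sf T}=J-2iy\,XQX^{\sf T}.
\end{align*}
Therefore
\begin{equation}\label{RQ}
R(\Pi\gamma(z))=R(\Pi)+y\,\Xi Q\Xi^*,\qquad\Pi\gamma(z)X=\Xi T.
\end{equation}
So $\Pi\gamma(z)$ is a period matrix and $H(\Pi\gamma(z),X)=H(z)$.

Let $e_j$ be the standard basis of $\R^n$. From $Te_j=(z_j-z)APe_j$ we obtain
\begin{equation}\label{factor}
\gamma(z)=\gamma_j(z)\,U_{x_j}(\theta_j(z)),\qquad\gamma_j=I+XA_jX^{\sf T}J,\qquad
A_j=A\Big(I-\frac{Pe_je_j^{\sf T}}{P_{jj}}\Big).
\end{equation}
The $j$-th row of the last bracket is zero. Thus $\gamma_j$ is holomorphic at $z_j$,
and $\gamma_j(z_j)\in G$. Consider now the subharmonic function
\[ \phi(z)=\frac1k\log|F(\Pi\gamma(z))|^2+\log\det R(\Pi)+r\sum_j\im\theta_j(z) \]
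on the upper half plane. By (\ref{RQ}), the sum of its first two terms is at most
$\sup u$. By (\ref{decay}) and (\ref{factor}), $\phi$ is also bounded above near each
$z_j$. So it is bounded above everywhere. At real points $x\ne z_j$ it has the
boundary values $u(\Pi\gamma(x))$, and $\phi(iy)=u(\Pi\gamma(iy))-\chi$. Hence
\[ u(\Pi\gamma(iy))\le\chi+\int_\R u(\Pi\gamma(x))\,d\omega_y(x). \]
The matrices $\gamma(z)$ commute with $G_X$, so we can exponentiate and average as in
Lemma \ref{mono}.
\end{pf}

By a {\em shear} of a matrix $H'$ we mean a Gram matrix of the form $S^{\sf T}H'S$,
where $S=I+e_jq^{\sf T}$ for some $j$ and some $q\in\R^n$ with $q_j=0$.

\begin{lem}\label{shape}
Assume that $H$ is regular, that $1\le P_{jj}=\Ot(1)$ and $z_j=\Ot(g)$, and that
$|z_j-z_l|^{-1}=\Ot(1/g)$ for $j\ne l$. Then the matrix $P$ given by (\ref{pick}) is
positive definite, and the following hold for real $x\notin\{z_j\}$.
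\begin{enumerate}
\item $H(x)$ is a shear of a regular matrix $H'$, with $H'_{jj}=H_{jj}+\Ot(1)$ and
$H'_{jl}=\Ot(\sqrt g)$ for $j\ne l$. These two exponents do not depend on the exponent
in the bound for $H_{jj}-r$.
\item If $\vartheta:=g/\min_j|x-z_j|=\Ot(1)$, then the coordinates (\ref{coord}) of
$H(x)$ and of $H$ differ by $\Ot(\vartheta)$.
\item For $y\ge g^{3/2}$ we have $yQ(iy)=y^{-1}(P^{-1}+\Ot(g/y))$ and
\[ \chi=\frac1y\Big(\tr(P^{-1}H)-r\sum_j\frac1{P_{jj}}\Big)+\Ot(g^2/y^2). \]
\end{enumerate}
\end{lem}

\begin{pf}
The off-diagonal entries of $P$ are $\Ot(g^{-1/2})$, so $P$ is positive definite.

In part 2, $A$ is the sum of a diagonal matrix $\Ot(\vartheta/g)$ and a matrix
$\Ot(\vartheta g^{-3/2})$. The matrix $m=\Ot(\sqrt g)$ has zero diagonal. Hence
$T-I=\Ot(\vartheta g^{-1/2})$, and the diagonal entries of $T-I$ are
$\Ot(\vartheta/g)$. Now expand $H(x)=T^{\sf T}HT$.

For part 1, let $z_j$ be a pole nearest to $x$. By (\ref{factor}), $H(x)$ is the shear
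of $H'=T_j^{\sf T}HT_j$ by $S=I+\theta_j(x)e_je_j^{\sf T}m$, where $T_j=I+A_jm$. The
matrix $A_j$ involves only the numbers $(z_l-x)^{-1}$ with $l\ne j$, which are
$\Ot(1/g)$. So the computation of part 2 applies to $T_j$ with $\vartheta=\Ot(1)$. In
it, the diagonal of $H$ enters only through the bound $H_{jj}\le2r$.

Part 3 follows from $(Z-iy)^{-1}=iy^{-1}(I+\Ot(g/y))$.
\end{pf}

Write $P_{jj}=d_j$ and $P_{jl}=E_{jl}/\sqrt g$ for $j\ne l$. Under the hypotheses of
the lemma, the expansion of $P^{-1}$ to second order gives
\begin{equation}\label{cost}
\begin{split}
\frac gr\Big(\tr(P^{-1}H)-r\sum_j\frac1{d_j}\Big)
={}&\sum_j\frac{\sigma_j}{d_j}
+\sum_{j<l}\frac{(d_j^{-1}+d_l^{-1})E_{jl}^2-2\xi_{jl}E_{jl}}{d_jd_l}\\
&+\Ot(g^{-1/2}).
\end{split}
\end{equation}

\section{Estimates for the averages.}

\subsection{Upper bounds.}
In this subsection $H$ has size $n\le L$, and $g^{-1}\le t\le2^{-n}t_0$. We denote by
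$h_j(H)$ the quotient of the $j$-th leading principal minor of $H$ by the preceding
one.

\begin{lem}\label{long}
Let $H$ be a Gram matrix with $H=\Ot(g)$, $H^{-1}=\Ot(1/g)$ and $h_j(H)\ge r+L^3$ for
all $j$. Then $\Psi_t(H)\le(1+\Ot(t/g^2))\,W_t$.
\end{lem}

\begin{pf}
Let $U$ be a random real symmetric matrix whose entries on and above the diagonal are
independent and uniform in $[0,1]$. Let $H^{(j)}$ be the leading $j\times j$ block of
$H+g^{-2}(nI+U)$. Let $a_j(s)$ be the mean of $\Psi_s(H^{(j)})$, with $a_0(s)=W_s$. By
Lemma \ref{mono},
\[ \Psi_t(H)\le(1+\Ot(t/g^3))\,a_n(t). \]

Let $f_j$ be the density of the law of $H^{(j)}$ with respect to $\nu$, and write
$f_j=f_{j-1}\,\psi$. The last row of $H^{(j)}$ varies in a box of volume $g^{-2j}$, and
\[ \delta(H^{(j)})/\delta(H^{(j-1)})\ge g^{-O(n)}\big(h_j(H^{(j)})/r\big)^g\ge e^{cL^3}. \]
Hence $\psi\le g^{-40}$. For a primitive $(j-1)$-tuple $X$, let $Y(X)$ be the sum of
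$\psi(H(\Pi,(X,v)))$ over all $v$ such that $(X,v)$ is primitive. By Lemma \ref{mean},
$\E\sum_Xf_{j-1}=\E\sum_Xf_{j-1}Y=1$. We split $\E\sum_Xf_{j-1}Y^2$ according to the
position of the two vectors $v,v'$.

The primitive tuples $(X,v,v')$ contribute $1+O(g^{-40})$, by Lemmas \ref{mean} and
\ref{amalg}. Those of index at least $2$ contribute $O(2^{-g})$, by (\ref{index}). In
the remaining case $v'=\pm v+Xq$ with $q$ integral. The box is so small that at most
one $q$ is possible for each sign, so this case contributes at most $2g^{-40}$.

We conclude that $\E\sum_Xf_{j-1}(Y-1)^2\le\epsilon^2$, with $\epsilon=O(g^{-20})$. By
(\ref{unfold}) and the Cauchy--Schwarz inequality,
\[ a_j(s)\le a_{j-1}(s)+\epsilon\,a_{j-1}(2s)^{1/2}. \]
Induction on $j$ now gives $a_j(s)\le(1+2j\epsilon)W_s$ for all $s\le2^{-j}t_0$,
since $a_{j-1}(2s)\le2W_{2s}\le4W_s^2$ by the inductive hypothesis and
Lemma \ref{gap}.
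\end{pf}

The lemma applies also to any shear $S^{\sf T}H'S$ of a regular matrix $H'$ such that
\begin{equation}\label{enough}
H'_{jj}\ge r+L^3+\frac{2n}r\max_{l\ne l'}|H'_{ll'}|^2\qquad\mbox{for all }j.
\end{equation}
Indeed, by the invariance of $\Psi_t$ under ${\rm GL}_n(\Z)$ we may assume that
$S=I+e_1q^{\sf T}$, with the entries of $q$ in $[0,1)$. Then $S$ and $S^{-1}$ are
$\Ot(1)$, the shear has the same leading principal minors as $H'$, and
(\ref{enough}) gives $h_j(H')\ge r+L^3$.

\begin{prop}\label{upper}
If $H$ is a shear of a regular matrix, then $\Psi_t(H)\le(1+\Ot(t/g))\,W_t$. If $H$ is
itself regular, then $\Psi_t(H)\le(1+\Ot(t/g^2))\,W_t$.
\end{prop}

\begin{pf}
Let $\beta$ be a sufficiently large fixed power of $L$. If $H=S^{\sf T}H'S$ with $H'$
regular, then $H'+\beta I$ satisfies (\ref{enough}) and
$\det(H'+\beta I)/\det H'=1+\Ot(1/g)$. The first assertion follows from
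Lemma \ref{mono}, with $\Delta=\beta S^{\sf T}S$, and Lemma \ref{long}.

Now let $H=H(\Pi,X)$ be regular. We use the construction of Section \ref{Discs} with
$P_{jj}=1$, $z_j=jg$ and $y=r^2/\beta$. At $z=iy$ we have $T=I+\Ot(g^{-3/2})$ and
$yQ=y^{-1}(I+\Ot(g^{-1/2}))$. The identities (\ref{RQ}) show that
$\Pi^\sharp=\Pi\gamma(iy)^{-1}$ is again a period matrix. They also show that
$H^\sharp=H(\Pi^\sharp,X)$ satisfies $H^\sharp(iy)=H$, and so
\[ H^\sharp=(TH^{-1}T^*-yQ)^{-1}=H+\beta I+\Ot(g^{-1/2}). \]
By part 1 of Lemma \ref{shape}, for large enough $\beta$ every $H^\sharp(x)$ is a shear
of a regular matrix satisfying (\ref{enough}). So Lemma \ref{long} applies on the whole
boundary of the disc. By part 3 of Lemma \ref{shape} and (\ref{cost}) we have
$\chi=\Ot(g^{-2})$. Proposition \ref{disc}, applied to $H^\sharp$, gives the second
assertion.
\end{pf}

\subsection{Stars.}\label{Stars}
We fix the parameters
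\[ a=10\sqrt L,\qquad\rho=L^{2/3},\qquad d=\frac{4a^2}\rho,\qquad
K=\Big\lceil\frac{4a^2d}\rho\Big\rceil,\qquad n=K+1,\qquad t=2^{-n-1}t_0. \]
Then $n=O(L^{2/3})$ and $t=g^{-o(1)}$, so Proposition \ref{upper} holds for both $t$
and $2t$. From now on the indices run from $0$ to $K$. For $j\ge1$ put $\mu_j=1+j/K$
and $\sigma_j'=\sigma_j-\xi_{0j}^2$. A {\em star} is a Gram matrix whose coordinates
(\ref{coord}) satisfy
\begin{gather*}
\sigma_0\in[a^2,a^2+1],\\
\sigma_j'\in[-\rho-1,-\rho],\qquad\xi_{0j}\in[a,a+1],\qquad
\eta_{0j}\in[\mu_j,\mu_j(1+1/a)]\qquad(j\ge1),\\
|\xi_{jl}|\le1,\qquad|\eta_{jl}|\le1/(aK)\qquad(1\le j<l).
\end{gather*}
Thus all vectors of a star have norm larger than $r$, but for $j\ge1$ the norm of
$x_j$ drops below $r$ when a suitable real multiple of $x_0$ is subtracted. Stars are
regular. We denote the set of stars by $\Omega$.

By (\ref{gauss}), up to a factor $1+o(1)$ the restriction of $\nu$ to $\Omega$ is a
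product measure in the variables $\sigma_0,\sigma_j',\xi_{jl},\eta_{jl}$. Each factor
has a density which varies by a bounded ratio on its interval, and each
$\eta$-interval contains many points of $(\sqrt g/r)\Z$.

Let ${\cal I}$ be a set of $\ell\ge1$ indices. Let $p_{\cal I}$ be the density, with
respect to $\nu$, of the law of the submatrix $H_{\cal I}$ of a $\nu$-random star. In the
coordinates (\ref{coord}) this law has density at most $(CaK)^{\ell^2}$. On its support
$\nu$ has density at least $e^{a^2}(Me^{-\rho-1})^\ell C^{-\ell^2}$, whether or not
$0\in{\cal I}$. We choose $C_0$ so large that $M\ge e^{\rho+1}(C^2aK)^n$. Then
\begin{equation}\label{spread}
p_{\cal I}\le e^{-a^2}=g^{-100}\qquad\mbox{for every }{\cal I}\ne\emptyset .
\end{equation}
In particular $\nu(\Omega)\ge1$.

\begin{prop}\label{star}
Let $f$ be supported on $\Omega$, with $0\le f\le2$ and
$N:=\int f\,d\nu\ge\nu(\Omega)/2$. Then
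\[ \int f\,\Psi_t\,d\nu=\big(1+O(g^{-20})\big)\,N\,W_t . \]
\end{prop}

\begin{pf}
Put $\Theta=\sum_{X\ {\rm primitive}}f(H(\Pi,X))$. Call a non-zero vector of $\Z^{2g}$
short if its norm is at most $r+L^2$. The vectors of a star are short. Let ${\cal G}$ be
the event that every system of at most $2n$ short vectors, no two of them equal up to
sign, is primitive. Write $\Theta=\Theta'+\Theta''$, where $\Theta'=\Theta\,1_{\cal G}$.

We first show that
\begin{equation}\label{bad}
\E\,\Theta''\le e^{-cg}.
\end{equation}
Call a tuple tame if it is primitive, consists of short vectors, and has
$\|H-rI\|\le r/10$. The only short vectors in the span of a tame tuple are its members
and their negatives. Suppose that ${\cal G}$ fails and that $X$ contributes to $\Theta$.
Then $X$ is tame. We append to it, one at a time, the vectors of a system which
violates ${\cal G}$, omitting those already present up to sign. At some step we reach a
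tame tuple $X'$ of length less than $3n$ and a short vector $v$ outside its span, such
that $(X',v)$ is not tame. So $\Theta''$ is at most twice the number of such pairs. Each
of them has index at least $2$, or is primitive with $\|H-rI\|>r/10$. Now (\ref{bad})
follows from Lemma \ref{mean}, (\ref{index}) and (\ref{rough}).

Next we estimate $\E\,\Theta'^2$. On ${\cal G}$, two tuples which contribute to $\Theta$
have some vectors in common up to sign, and their union is primitive once the
repetitions are removed. We apply Lemmas \ref{mean} and \ref{amalg} to each pattern of
coincidences. The pairs with no common vector contribute at most $(1+O(g^{-40}))N^2$. If
the common vectors have the indices ${\cal I}\ne\emptyset$ in the second tuple, the
contribution is $O(\nu(\Omega)^2\sup p_{\cal I})$. There are at most
$(2n+1)^n=g^{o(1)}$ patterns. By (\ref{spread}) we get
$\E\,\Theta'^2\le(1+O(g^{-40}))N^2$. Since $\E\,\Theta=N$, this and (\ref{bad}) give
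\[ \E(\Theta'-N)^2=O(g^{-40})N^2. \]

By the Cauchy--Schwarz inequality and Lemma \ref{gap},
$\E[e^{tu}\Theta']=(1+O(g^{-20}))NW_t$. Moreover
\[ \E[e^{tu}\Theta'']^2\le\E\,\Theta''\cdot\int f\,\Psi_{2t}\,d\nu\le4e^{-cg}NW_t^2, \]
by (\ref{bad}), Proposition \ref{upper} and Lemma \ref{gap}. We conclude by
(\ref{unfold}).
\end{pf}

\subsection{Proof of Theorems A and B.}
To a star $H$ we attach the disc of Section \ref{Discs} with
\[ z_0=0,\quad P_{00}=1,\qquad z_j=r\mu_j/a,\quad P_{jj}=d\quad(j\ge1),\qquad y=g^3. \]
The hypotheses of Lemma \ref{shape} are satisfied. By (\ref{pick}) we have
$E_{0j}=a\eta_{0j}/\mu_j\in[a,a+1]$, and $|E_{jl}|\le1/(l-j)$ for $1\le j<l$. In
(\ref{cost}), the terms belonging to an index $j\ge1$ and to the pair $(0,j)$ add up to
\[ \frac1d\Big(\sigma_j'+(E_{0j}-\xi_{0j})^2+\frac{E_{0j}^2}d\Big)
\le\frac1d\Big(-\rho+1+\frac{(a+1)^2}d\Big)\le-\frac{2\rho}{3d}. \]
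The pairs with $1\le j<l$ contribute $O(Kd^{-2}\log K)$ in total. So the right hand side
of (\ref{cost}) is at most $a^2+2-K\rho/(2d)\le-1$. By part 3 of Lemma \ref{shape},
$\chi\le-c/y$. Proposition \ref{disc} gives, for every star $H$,
\begin{equation}\label{main}
\Psi_t(H(iy))\le e^{-ct/y}\int_\R\Psi_t(H(x))\,d\omega_y(x).
\end{equation}

Let $\Omega_0$ be the set of stars for which each of $\sigma_0,\sigma_j',\xi_{jl}$ is at
distance at least $L^{-3}$ from the ends of its interval. The product structure of $\nu$
shows that $\nu(\Omega_0)\ge\nu(\Omega)/2$. We average (\ref{main}) over $\Omega_0$ with
respect to $\nu$, and denote this average by $\langle\ \rangle$.

\medskip\noindent
{\bf The centre.} At $z=iy$ we have $T=I+\Ot(g^{-5/2})$ and $yQ=\Ot(g^{-3})$. For fixed
$m$, the map $\re H\mapsto\re H(iy)$ therefore moves regular matrices by $\Ot(1/g)$. Its
derivative is $I+\Ot(g^{-2})$, and it multiplies $\det H$ by $1+\Ot(g^{-2})$. So it maps
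$\Omega_0$ injectively into $\Omega$, and the image of $\nu|_{\Omega_0}$ has density at
most $2$. By Proposition \ref{star},
\[ \langle\Psi_t(H(iy))\rangle=(1+O(g^{-20}))\,W_t . \]

\medskip\noindent
{\bf Boundary points far from the poles.} Let $|x|\ge gL^{C_1}$, where $C_1$ is a large
constant. By part 2 of Lemma \ref{shape}, the map $H\mapsto H(x)=T^{\sf T}HT$ sends
$\Omega_0$ into $\Omega$. It preserves $\nu$, because $T$ depends only on $m$ and $x$ and
has determinant $1$. Proposition \ref{star} gives
\[ \langle\Psi_t(H(x))\rangle=(1+O(g^{-20}))\,W_t . \]

\medskip\noindent
{\bf Boundary points near the poles.} The points within $gL^{-C_1}$ of some $z_j$ form a
set of $\omega_y$-measure at most $ngL^{-C_1}/y$. On this set
$\Psi_t(H(x))\le(1+\Ot(t/g))W_t$, by part 1 of Lemma \ref{shape} and
Proposition \ref{upper}, with an exponent that does not depend on $C_1$. If $C_1$ is large
enough, the excess over $W_t$ contributes $o(t/y)W_t$ to the integral.

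\medskip\noindent
{\bf The remaining boundary points.} These form a set of $\omega_y$-measure $\Ot(g/y)$. On
it $H(x)$ is regular, by part 2 of Lemma \ref{shape}, so that
$\Psi_t(H(x))\le(1+\Ot(t/g^2))W_t$. The excess again contributes $o(t/y)W_t$.

\medskip
Putting the four estimates into (\ref{main}) and dividing by $W_t$, we obtain
\[ 1-O(g^{-20})\le e^{-ct/y}\big(1+o(t/y)+O(g^{-20})\big). \]
As $t/y=g^{-3-o(1)}$, this is false for large $g$. Hence $4\pi b/k<r$ for every non-zero
cusp form, that is, $(4\pi^2b/k)^g<M\,g!$. This proves Theorem \ref{thA}.

By Theorem \ref{thA} and (\ref{tai}),
\[ (g!)^{1/g}\le4\pi^2/s_g\le(M\,g!)^{1/g}. \]
Stirling's formula gives $e\,(g!)^{1/g}=g+\frac12\log g+O(1)$, and
$M^{1/g}=1+O(L^{2/3}\log L/g)$. Theorem \ref{thB} follows. \hfill$\Box$

\end{document}
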